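\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Oo}{\mathscr{O}}
\newcommand{\Dd}{\mathscr{D}}
\newcommand{\Ww}{\mathscr{W}}

\title[The uniformly bounded dual of $\GL_n(F)$]
{Classification of the uniformly bounded dual of $\GL_n(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a $p$-adic field. We classify the irreducible admissible
representations of $\GL_n(F)$, for all $n$, which act on a Hilbert space by
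uniformly bounded operators. They are the products of Speh representations
$u(\delta,k)$ twisted by $|\det|^x$, with $|x|<1/2$, in which the factors
with a given $k$ multiply to a representation with unitary central character.
Their products are irreducible, and those which are Hermitian are unitary.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$, let $G_n=\GL_n(F)$ and let
$\nu=|\det|$. Tadi\'c \cite{Ta} classified the unitary dual of $G_n$, starting
from Bernstein's theorem \cite{Be} that unitary parabolic induction preserves
irreducibility. S\'echerre \cite{Se} extended that theorem, known as U0, to
the inner forms of $G_n$, and so completed their classification as well. In
this paper we determine a larger set, the \emph{uniformly bounded dual} of
$G_n$. It consists of the irreducible admissible representations $\pi$ on a
Hilbert space such that $\sup_g\|\pi(g)\|<\infty$. We prove (Theorem
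\ref{main}) that, up to similarity, they are exactly the products
\[
\nu^{x_1}u(\delta_1,k_1)\times\dots\times\nu^{x_r}u(\delta_r,k_r)
\]
of twisted Speh representations, with $-1/2<x_i<1/2$, such that
\[
\sum_{i\,:\,k_i=k}x_i\deg(\delta_i)=0\qquad\text{for every }k\geqslant1.
\]
Thus the symmetry $x\mapsto-x$ of the complementary series is replaced by one
linear equation for each $k$.

The subject goes back to Ehrenpreis and Mautner \cite{EM}. Kunze and Stein
\cite{KS1,KS2} constructed uniformly bounded representations of
$\SL_2(\mathbb R)$ and $\SL_n(\mathbb C)$ by analytic continuation of the
principal series. Stein \cite{St} did so for a degenerate series of
$\SL_{2n}(\mathbb C)$, Sally \cite{Sa} for $\SL_2(F)$, and Cowling \cite{Co}
for groups of real rank one. For spherical functions of
$\mathrm{PGL}_2(\mathbb Q_p)$, sharp results are in \cite{HSS}. In higher
rank, Lafforgue's strong property (T) \cite{La} shows that the trivial
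representation is isolated among the uniformly bounded ones. To our knowledge,
the uniformly bounded dual has not been determined before for any simple group
of split rank at least two.

The proof in \cite{Se} goes through Hecke algebras, but equivalences of blocks
do not preserve uniform boundedness (Remark \ref{hecke}). We work instead with
the mirabolic subgroup, and the argument has three steps. In the first
(Section \ref{derivatives} and \S\ref{necessity}), we extend the unitarity
criterion of \cite[\S7]{Be} to norms which are only invariant up to a bounded
factor. It follows that U0 holds for uniformly bounded representations, and
that the Hermitian ones are unitary. Tadi\'c's factorization method then shows
that our conditions are necessary. For the converse we may assume that all
$k_i$ are equal to one integer $k$. As in the work of Kunze and Stein, it is
enough to bound the action of a single element of the group. The second step
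(\S\ref{generic}) does this for $k=1$. Here the operator is diagonalized by
Rankin--Selberg $\gamma$-factors, and the linear equation is what cancels
their growth with the conductor. The third step (\S\ref{speh}) passes from
$k-1$ to $k$. It uses an exchange of root subgroups which we adapt from the
work of Lapid and Mao \cite{LM2} on the unitary structure of Speh
representations.

In the last section we deduce that irreducible uniformly bounded
representations satisfy the same sharp decay estimates as unitary ones. We
also show that our list controls the spectral radius of Hecke operators in any
uniformly bounded representation, admissible or not. The non-split inner forms
of $G_n$ and the Archimedean fields are not treated here.

\section{Notations and preliminaries}

\subsection{}

Let $\Oo$ be the ring of integers of $F$, let $\varpi$ be a uniformizer, and
write $|\varpi|=q^{-1}$. Fix a character $\psi$ of $F$ which is trivial on
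$\Oo$ but not on $\varpi^{-1}\Oo$. Let $Z_n$ be the centre of $G_n$ and let
$K_n=\GL_n(\Oo)$. The group $G_0$ is trivial. Representations are smooth and
complex, unless they are said to act on a Hilbert space.

Let $R$ be the direct sum over $n\geqslant0$ of the Grothendieck groups of
finite length representations of $G_n$. Normalized parabolic induction,
written $\times$, makes $R$ a polynomial ring over $\mathbb Z$
\cite[7.5]{Ze}. In particular $R$ is commutative and factorial.

Let $\sigma$ be an irreducible representation of $G_n$, with central character
$\omega_\sigma$. We put $\deg(\sigma)=n$ and write $\sigma^+$ for the complex
conjugate of the contragredient $\sigma^\vee$. We call $\sigma$
\emph{Hermitian} if $\sigma^+\simeq\sigma$. The real number $e(\sigma)$ is
defined by $|\omega_\sigma(z)|=|z|^{e(\sigma)}$ for $z\in F^\times$, and it is
$0$ if $n=0$. The \emph{exponents} of a representation of finite length are
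the numbers $e(\sigma)$ for its irreducible subquotients $\sigma$. Exponents
add under $\times$, and $e(\nu^x\sigma)=e(\sigma)+nx$ for real $x$.

\subsection{}

All our norms come from positive definite Hermitian forms. We write
$A\asymp B$ if $C^{-1}A\leqslant B\leqslant CA$ for some constant $C$. A norm
on a representation of a group $H$ is \emph{$H$-bounded} if
$\|hv\|\asymp\|v\|$, uniformly in $h\in H$ and $v$. A representation of $H$ is
\emph{bounded} if it has such a norm. A bounded irreducible representation
$\sigma$ of $G_n$ has $e(\sigma)=0$.

If $\pi$ is admissible and bounded, then averaging over a compact open
subgroup is a continuous projector of finite rank. Hence $\pi$ is the space of
smooth vectors in its completion. To describe the uniformly bounded dual up to
similarity, we must therefore find the bounded irreducible representations,
and their bounded norms up to equivalence.

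\subsection{}\label{induction}

Let $S\subset H$ be closed subgroups of $G_n$. Let $\Delta$ be the positive
character of $S$ such that the functions on $H$ with
$\varphi(sh)=\Delta(s)\varphi(h)$ are the densities on $S\backslash H$. Let
$E$ be a Hilbert space with a continuous action of $S$ by operators of norm at
most $C$. Choose a Borel section of $H\to S\backslash H$. For a measurable
function $\varphi:H\to E$ satisfying
\[
\varphi(sh)=\Delta(s)^{1/2}s\varphi(h),
\]
let $\|\varphi\|^2$ be the integral of the density which agrees with
$h\mapsto\|\varphi(h)\|^2$ on the image of the section. The functions of
finite norm form a Hilbert space $\Ind_S^HE$.

Changing the section changes the norm by a factor at most $C$, and a right
translation amounts to such a change. So $\Ind_S^HE$ is a bounded
representation of $H$, which is unitary if $E$ is. The two usual rules below
hold up to equivalence of norms, because the usual maps are isometries for
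suitable sections.
\begin{itemize}
\item Induction is transitive.
\item If $H'\subset H$ is a closed subgroup such that $SH'$ is open with
negligible complement, then restriction of functions identifies $\Ind_S^HE$
with $\Ind_{S\cap H'}^{H'}E$.
\end{itemize}
When $E$ is a smooth representation with a bounded norm, $\Ind_S^HE$ means the
representation induced from its completion.

\begin{lemm}\label{stable}
Let $\pi$ and $\pi'$ be bounded representations of finite length of $G_n$ and
$G_{n'}$. Then every subquotient of $\pi$, its conjugate contragredient
$\pi^+$, and $\pi\times\pi'$ are bounded.
\end{lemm}

\begin{proof}
Use the continuous projectors of finite rank above. They show that a
subrepresentation is closed, so that the quotient seminorm is a norm. They
also show that a smooth linear form is continuous, so that the dual norm is
finite. For the product, induce the Hilbert tensor product.
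\end{proof}

\subsection{}

Let $\Dd^u$ be the set of classes of unitary irreducible representations of
the $G_d$, $d\geqslant1$, which are square integrable modulo the centre. For
$\delta\in\Dd^u$ and $k\geqslant1$, the Speh representation $u(\delta,k)$ is
the unique irreducible quotient of
\[
\nu^{(k-1)/2}\delta\times\nu^{(k-3)/2}\delta\times\dots\times
\nu^{(1-k)/2}\delta .
\]
We let $u(\delta,0)$ be the trivial representation of $G_0$.

\begin{theo}[Tadi\'c \cite{Ta}]\label{tadic}
\begin{enumerate}
\item[(i)] Every product of representations of the form $u(\delta,k)$ or
$\nu^xu(\delta,k)\times\nu^{-x}u(\delta,k)$, with $0<x<1/2$, is irreducible
and unitary. Every unitary irreducible representation is such a product.
\item[(ii)] For $k\geqslant1$, the representation $u(\delta,k)$ is a prime
element of $R$.
\end{enumerate}
\end{theo}

\subsection{}

A \emph{datum} is a finite multiset of triples $(\delta_i,k_i,x_i)$ with
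$\delta_i\in\Dd^u$, $k_i\geqslant1$ and $-1/2<x_i<1/2$. We write
$d_i=\deg(\delta_i)$, and attach to the datum the representation
\begin{equation}\label{product}
\pi=\nu^{x_1}u(\delta_1,k_1)\times\dots\times\nu^{x_r}u(\delta_r,k_r).
\end{equation}
By Theorem \ref{tadic}, $\pi\times\pi^+$ is irreducible and unitary. So $\pi$
is irreducible. It determines the datum by unique factorization, since
twisting by $\nu^x$ is an automorphism of $R$.

\begin{defi}
A datum is \emph{balanced} if $\sum_{i:k_i=k}d_ix_i=0$ for every
$k\geqslant1$.
\end{defi}

\begin{theo}\label{main}
An irreducible representation of $G_n$ is bounded if and only if it is
attached to a balanced datum. Any two $G_n$-bounded norms on it are then
equivalent.
\end{theo}

\begin{exem}
A generic irreducible representation
$\nu^{x_1}\delta_1\times\dots\times\nu^{x_r}\delta_r$, with $x_i$ real, is
bounded if and only if its central character is unitary and $|x_i|<1/2$ for
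all $i$. For the principal series of $G_3$, the possible real parts fill an
open hexagon.
\end{exem}

\begin{rema}\label{hecke}
Let $\chi_1,\chi_2$ be unitary characters of $F^\times$ whose quotient is
ramified. Parabolic induction is an equivalence between the corresponding
blocks of $G_1\times G_1$ and $G_2$. The representation
$\nu^x\chi_1\times\nu^{-x}\chi_2$ is bounded for $|x|<1/2$, while the inducing
character is bounded only for $x=0$. The Zelevinsky involution does not
preserve boundedness either. If $\mathrm{St}_2$ and $1_2$ are the Steinberg
and trivial representations of $G_2$, and $0<|x|<1/4$, then the representation
$\nu^x\mathrm{St}_2\times\nu^{-2x}$ of $G_3$ is bounded and
$\nu^x1_2\times\nu^{-2x}$ is not.
\end{rema}

\section{Derivatives of bounded representations}\label{derivatives}

This section characterizes the irreducible representations which have a norm
bounded under the mirabolic subgroup. For invariant norms, the result is due
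to Bernstein \cite[\S7]{Be}.

\subsection{}

Let $P_n\subset G_n$ be the group of matrices with last row $(0,\dots,0,1)$.
We have $P_n=G_{n-1}\ltimes V_n$, with $V_n\simeq F^{n-1}$. For
$n\geqslant2$, we view $\psi$ as the character $u\mapsto\psi(u_{n-1,n})$ of
$V_n$. Its stabilizer in $G_{n-1}$ is $P_{n-1}$. For a representation $\tau$
of $P_n$, put
\[
\Psi\tau=\tau_{V_n},\qquad \Phi\tau=\nu^{-1/2}\tau_{V_n,\psi},\qquad
\tau^{[j]}=\Psi\Phi^{j-1}\tau\quad(1\leqslant j\leqslant n),
\]
where the subscripts denote unnormalized coinvariants. These functors are
exact. The representation $\tau^{[j]}$ of $G_{n-j}$ is the
Bernstein--Zelevinsky derivative twisted by $\nu^{1/2}$. The \emph{depth} of a
non-zero $\tau$ is the largest $j$ with $\tau^{[j]}\neq0$. We apply this to
representations $\pi$ of $G_n$ by restriction, and put
$\pi^{[0]}=\nu^{1/2}\pi$. If $\pi$ is irreducible of depth $h$, we write
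$\pi^-=\pi^{[h]}$. We shall use the following facts.
\begin{enumerate}
\item[(D1)] Derivatives preserve finite length, and in $R$ we have
$(\pi_1\times\pi_2)^{[j]}=\sum_{a+b=j}\pi_1^{[a]}\times\pi_2^{[b]}$
\cite[\S4]{BZ2}.
\item[(D2)] If $\pi$ is irreducible, then $\pi^-$ is irreducible and
$(\pi^+)^-\simeq(\pi^-)^+$. Every non-zero $P_n$-subrepresentation of $\pi$
has the same depth as $\pi$ \cite[6.8, 7.10, 8.1]{Ze}.
\item[(D3)] The representation $\nu^xu(\delta,k)$ has depth $\deg(\delta)$,
and $(\nu^xu(\delta,k))^-=\nu^xu(\delta,k-1)$. This follows from
\cite[8.1]{Ze} and the Zelevinsky parameters of Speh representations
\cite[Appendix]{Ta}.
\end{enumerate}

\begin{theo}[Bernstein \cite{Be}]\label{bernstein}
If $\pi$ is an irreducible representation of $G_n$, then every $P_n$-invariant
bilinear form on $\pi\times\pi^\vee$ is $G_n$-invariant.
\end{theo}

\subsection{}\label{localization}

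We recall how a representation is localized along a vector group
\cite[\S\S2, 5]{BZ1}. Let $H$ be a closed subgroup of a general linear group,
acting linearly on an $F$-vector space $V$, and let $\tau$ be a representation
of $H\ltimes V$. By Fourier transform, each compact open subset $U$ of the
dual group $\widehat V$ defines a projector $p_U$ on $\tau$. These projectors
are additive in $U$, and $p_Up_{U'}=p_{U\cap U'}$. The \emph{support} of a
vector $v$ is the complement of the union of the $U$ with $p_Uv=0$. It is
compact. A character $\theta$ belongs to it if and only if $v$ has non-zero
image in $\tau_{V,\theta}$. The vectors supported on the trivial character are
those fixed by $V$.

Suppose that the $H$-orbit of $\theta$ is open, with stabilizer $H_\theta$.
Let $f_v(h)$ be the image of $hv$ in $\tau_{V,\theta}$.
\begin{enumerate}
\item[(L)] The vectors supported in the orbit of $\theta$ form a
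subrepresentation. The map $v\mapsto f_v$ identifies it with the unnormalized
compact induction of $\tau_{V,\theta}$ from $H_\theta V$ to $HV$.
\end{enumerate}

\subsection{}

Let $m=n-1\geqslant1$. We apply \S\ref{localization} to $H=G_m$, $V=V_n$ and
$\theta=\psi$. We identify $\widehat V$ with the space $F^m$ of row vectors,
so that $\psi$ becomes $\xi_0=(0,\dots,0,1)$. For $g\in G_m$ we have
\begin{equation}\label{commute}
p_U\,g=g\,p_{Ug},\qquad \vol(Ug)=\nu(g)\vol(U).
\end{equation}
Put $z=\varpi\cdot1_m\in Z_m$. The sets $\Omega_j=\xi_0z^jK_m$, for
$j\in\mathbb Z$, partition $F^m\smallsetminus\{0\}$. Given a $P_m$-bounded
norm $\|\cdot\|'$ on $\Phi\tau$, set
\begin{equation}\label{N}
\mathcal N(v)^2=\sum_{j\in\mathbb Z}\int_{K_m}
\bigl(\|f_v(z^j\kappa)\|'\bigr)^2\,d\kappa .
\end{equation}
For the subgroup $P_mV_n$ of $P_n$, the character $\Delta$ is $\nu$. Hence
$\mathcal N(v)$ is equivalent to the norm of $f_v$ in
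$\Ind_{P_mV_n}^{P_n}(\Phi\tau\otimes\psi)$. It is proportional to that norm if
$\|\cdot\|'$ is invariant.

\begin{lemm}\label{fibre}
Let $\tau$ be a representation of $P_n$ with no non-zero $V_n$-fixed vector,
and such that $\Psi\tau$ has finite length.
\begin{enumerate}
\item[(i)] Suppose that $\tau$ has a $P_n$-bounded norm. Then the exponents of
$\Psi\tau$ are positive, and this norm is equivalent to $\mathcal N$ for some
$P_m$-bounded norm on $\Phi\tau$.
\item[(ii)] Suppose that the exponents of $\Psi\tau$ are positive. Then, for
any $P_m$-bounded norm on $\Phi\tau$, the sum $\mathcal N$ is finite and is a
$P_n$-bounded norm on $\tau$. It is invariant if the given norm is.
\end{enumerate}
\end{lemm}

\begin{proof}
(i) The group $Z_mK_mV_n$ is amenable. After averaging the Hermitian form with
an invariant mean, we may assume that the norm is invariant under this group.
The $p_U$ are then orthogonal projectors, and $\mu_v(U)=\|p_Uv\|^2$ defines a
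measure on $F^m$ of total mass $\|v\|^2$.

Let $e$ be an exponent of $\Psi\tau$. Then $z$ has an eigenvector in
$\Psi\tau$ whose eigenvalue $c$ satisfies $|c|=q^{-e}$. Lift it to
$v\in\tau$. The support of $zv-cv$ does not contain $0$. So (\ref{commute})
gives, for all large $j$,
\[
z\,p_{\Omega_{j+1}}v=c\,p_{\Omega_j}v,\qquad
\mu_v(\Omega_{j+1})=|c|^2\mu_v(\Omega_j).
\]
Suppose that $|c|\geqslant1$. As $\mu_v$ is finite, $p_{\Omega_j}v=0$ for
large $j$. For a small ball $U$ around $0$, the vector $p_Uv$ is then fixed by
$V_n$, and it has the same non-zero image in $\Psi\tau$ as $v$. This
contradicts the hypothesis. Hence $e>0$.

Now let $v$ be arbitrary. The seminorm $v\mapsto\mu_v(\{0\})^{1/2}$ factors
through $\Psi\tau$ and is invariant under $z$. On $\Psi\tau$, the operator $z$
is annihilated by a polynomial whose roots have modulus less than $1$. This
seminorm is therefore zero.

The measure $\mu_v$ is invariant under the stabilizer of $v$ in $K_m$, whose
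orbits on $F^m\smallsetminus\{0\}$ are open. So $\mu_v$ has a locally constant
density there. Its density at $\xi_0$ depends only on $f_v(1)$, and we define
\[
\bigl(\|f_v(1)\|'\bigr)^2=\|p_Uv\|^2/\vol(U)
\]
for any sufficiently small compact open neighbourhood $U$ of $\xi_0$. If this
is zero, then $p_Uv=0$ and $f_v(1)=0$. So $\|\cdot\|'$ is a norm on
$\tau_{V_n,\psi}$. An element $g\in P_m$ fixes $\xi_0$, and (\ref{commute})
gives
\[
\|f_{gv}(1)\|'\asymp\nu(g)^{1/2}\|f_v(1)\|',
\]
uniformly in $g$ and $v$. This says that $\|\cdot\|'$ is $P_m$-bounded on
$\Phi\tau$. For $g\in Z_mK_m$, the same relations show that the density of
$\mu_v$ at $\xi_0g$ is $\nu(g)^{-1}(\|f_v(g)\|')^2$. Integrating over the
$\Omega_j$, we find that $\|v\|$ is a constant multiple of $\mathcal N(v)$.

(ii) The terms of (\ref{N}) vanish for $j\ll0$, because $v$ has compact
support. Choose a polynomial $Q$, with roots of modulus less than $1$, such
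that $Q(z)$ annihilates $\Psi\tau$. The support of $Q(z)v$ does not contain
$0$. So, for large $j$, the sequence $j\mapsto f_v(z^j\kappa)$ satisfies the
linear recurrence with characteristic polynomial $Q$, and it decays
exponentially. Only finitely many such sequences occur as $\kappa$ varies.
Hence $\mathcal N(v)$ is finite. If it is zero, then $v$ is supported at $0$,
so $v=0$. The remaining assertions follow from \S\ref{induction}.
\end{proof}

\subsection{}

For $1\leqslant h\leqslant n$, let $U_h=V_{n-h+1}\cdots V_n$. This is the
group of upper unitriangular matrices whose off-diagonal entries lie in the
last $h$ columns. It has the character
\[
\psi_h(u)=\psi(u_{n-h+1,n-h+2}+\dots+u_{n-1,n}),
\]
which is fixed by $G_{n-h}$.

\begin{prop}\label{criterion}
Let $\pi$ be an irreducible representation of $G_n$ of depth $h$, with
$n\geqslant1$. Then $\pi$ has a $P_n$-bounded norm if and only if:
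\begin{enumerate}
\item[(a)] the representation $\pi^-$ is bounded;
\item[(b)] the exponents of $\pi^{[j]}$ are positive for $0<j<h$.
\end{enumerate}
Every such norm is equivalent to the norm given by the natural embedding
\begin{equation}\label{embedding}
\pi\hookrightarrow\Ind_{G_{n-h}U_h}^{P_n}(\pi^-\otimes\psi_h),
\end{equation}
for some bounded norm on $\pi^-$. If \textup{(b)} holds and $\pi^-$ is
unitary, then $\pi$ has a $P_n$-invariant norm.
\end{prop}

\begin{proof}
Put $\tau_j=\Phi^{j-1}\pi$. Suppose that $j<h$ and that $\tau_j$ has non-zero
vectors fixed by $V_{n-j+1}$. They form a subrepresentation. Applying (L) to
it $j-1$ times gives a $P_n$-subrepresentation of $\pi$ of depth $j$, contrary
to (D2). So Lemma \ref{fibre} applies to $\tau_1,\dots,\tau_{h-1}$. The group
$V_{n-h+1}$ acts trivially on $\tau_h$, which is the representation $\pi^-$ of
$G_{n-h}$.

Starting from a norm on $\pi$, apply part (i) of the lemma for
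$j=1,\dots,h-1$. Starting from (a) and (b), apply part (ii) in the opposite
order. The description (\ref{embedding}) follows by transitivity of induction.
\end{proof}

\section{Proof of the classification}

\subsection{}\label{necessity}

We begin with the analogue of U0 for bounded representations.

\begin{prop}\label{U0}
If $\pi_1$ and $\pi_2$ are bounded and irreducible, then so is
$\pi_1\times\pi_2$.
\end{prop}

\begin{proof}
We use induction on the total degree, and may assume that both degrees are
positive. Let $h_i$ be the depth of $\pi_i$. The exponents of $\pi_i^{[a]}$
are positive for $0\leqslant a<h_i$. For $a>0$ this is Proposition
\ref{criterion}, and for $a=0$ it follows from $e(\pi_i)=0$. Moreover
$\pi_i^-$ is bounded, so that $e(\pi_i^-)=0$. By (D1), the exponents of
$(\pi_1\times\pi_2)^{[j]}$ are positive for $j<h_1+h_2$.

Let $\sigma$ be an irreducible subquotient of $\pi_1\times\pi_2$. It is
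bounded by Lemma \ref{stable}. So $\sigma^-$ is bounded and $e(\sigma^-)=0$.
Therefore $\sigma$ has depth $h_1+h_2$. The derivative of that order of
$\pi_1\times\pi_2$ is $\pi_1^-\times\pi_2^-$, which is irreducible by
induction. By exactness, $\pi_1\times\pi_2$ has length one.
\end{proof}

\begin{prop}\label{hermitian}
A bounded Hermitian irreducible representation is unitary.
\end{prop}

\begin{proof}
Let $\pi$ be such a representation of $G_n$, with $n\geqslant1$. Then $\pi^-$
is bounded by Proposition \ref{criterion} and Hermitian by (D2). By induction
on $n$, it is unitary. Proposition \ref{criterion} now gives a $P_n$-invariant
inner product on $\pi$. As the complex conjugate of $\pi$ is $\pi^\vee$,
Theorem \ref{bernstein} shows that this inner product is $G_n$-invariant.
\end{proof}

\begin{prop}\label{necessary}
A bounded irreducible representation $\pi$ is attached to a balanced datum,
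and its bounded norm is unique up to equivalence.
\end{prop}

\begin{proof}
By Lemma \ref{stable} and Proposition \ref{U0}, the representation
$\pi\times\pi^+$ is bounded and irreducible. It is Hermitian, hence unitary.
By Theorem \ref{tadic}, it is a product in $R$ of prime elements
$\nu^xu(\delta,k)$ with $|x|<1/2$. Since $\pi$ divides it, $\pi$ has the form
(\ref{product}).

Apply the operation $\pi\mapsto\pi^-$ to it $j$ times, for $j\geqslant0$. By
(D1) and (D3), the result is the product of the $\nu^{x_i}u(\delta_i,k_i-j)$
with $k_i>j$. It is bounded, so its exponent vanishes:
\[
\sum_{i\,:\,k_i>j}(k_i-j)\,d_ix_i=0 .
\]
The second differences of these equations in $j$ say that the datum is
balanced. Uniqueness of the norm follows from (\ref{embedding}), by induction
on the degree.
\end{proof}

\subsection{}

It remains to show that the representation attached to a balanced datum is
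bounded. Group the factors of (\ref{product}) according to the value of $k_i$.
By Lemma \ref{stable}, it is enough to prove the following statement for each
$k\geqslant1$.

\medskip
\noindent\textbf{(S$_k$)}\ \ \emph{If $|x_i|<1/2$ for all $i$ and
$\sum_id_ix_i=0$, then the representation
$\pi=\nu^{x_1}u(\delta_1,k)\times\dots\times\nu^{x_r}u(\delta_r,k)$ is
bounded.}
\medskip

Put $d=\sum_id_i$ and $n=dk$. The central character of $\pi$ is unitary. If
$d=1$, then $\pi$ is a unitary character, so we assume $d\geqslant2$.

\begin{lemm}\label{one}
Let $\pi$ be a representation of $G_n$ with unitary central character and a
$P_n$-bounded norm. If one element $g_0\notin Z_nP_n$ acts continuously for
this norm, then the norm is $G_n$-bounded.
\end{lemm}

\begin{proof}
The group $P_n$ has two orbits on the lines of row vectors. Hence $G_n$ is the
union of $Z_nP_n$ and $Z_nP_ng_0P_n$.
\end{proof}

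\subsection{}\label{generic}

We now prove (S$_1$). The representation
$\pi=\nu^{x_1}\delta_1\times\dots\times\nu^{x_r}\delta_r$ is generic. Put
$m=n-1$ and $\vartheta=\max_i|x_i|<1/2$.

\begin{lemm}\label{gamma}
We have $|\gamma(1/2,\pi\times\sigma,\psi)|\asymp1$, uniformly over the
tempered irreducible representations $\sigma$ of $G_m$.
\end{lemm}

\begin{proof}
Write $\sigma$ as a product of representations $\sigma_j\in\Dd^u$. We compute
with Langlands parameters \cite{HT,He}. The factor in question is
\[
\prod_{i,j}\varepsilon(\tfrac12+x_i,\delta_i\times\sigma_j,\psi)\,
\frac{L(\frac12-x_i,\delta_i^\vee\times\sigma_j^\vee)}
{L(\frac12+x_i,\delta_i\times\sigma_j)} .
\]
Each $L$-factor is the inverse of a product of at most $n^2$ terms
$1-\alpha q^{-s}$ with $|\alpha|\leqslant1$. It is evaluated at a point
$s\geqslant1/2-\vartheta>0$. So the $L$-factors are uniformly bounded above
and below. The $\varepsilon$-factor has modulus $q^{-x_ia_{ij}}$, where
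$a_{ij}$ is the Artin conductor of the tensor product of the parameters of
$\delta_i$ and $\sigma_j$.

The parameter of a square integrable representation has a single slope (break)
for the upper ramification filtration. Call $s_i$ and $t_j$ the slopes for
$\delta_i$ and $\sigma_j$. If $t_j>s_i$, all slopes of the tensor product are
equal to $t_j$. Otherwise they are all at most $s_i$. The Swan conductor is
the sum of the slopes, and it differs from the Artin conductor by at most the
dimension. In both cases,
\[
\bigl|a_{ij}-d_i\deg(\sigma_j)\,t_j\bigr|\leqslant d_i\deg(\sigma_j)(1+s_i).
\]
Since $\sum_id_ix_i=0$, the sum $\sum_{i,j}x_ia_{ij}$ is bounded independently
of $\sigma$.
\end{proof}

Let $N$ be the upper unitriangular subgroup of $G_m$, with the generic
character defined by $\psi$. Let $w_n$ be the antidiagonal permutation matrix
of $G_n$. For $W$ in the Whittaker model $\Ww(\pi,\psi)$, the function
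$\widetilde W(g)=W(w_n{}^tg^{-1})$ belongs to $\Ww(\pi^\vee,\psi^{-1})$.
Define two $(N,\psi)$-equivariant functions on $G_m$ by
\[
\phi_W(g)=W(\diag(g,1)),\qquad
\phi_W^*(g)=\widetilde W(\diag(w_m{}^tg^{-1},1)).
\]

Let $t=\diag(t_1,\dots,t_m)$, let $t_n=1$ and let $\kappa\in K_m$. Then
$\phi_W(t\kappa)$ vanishes unless all $|t_i/t_{i+1}|$ are below a constant
depending on $W$. Moreover, for $0<\epsilon<1/2-\vartheta$,
\begin{equation}\label{gauge}
|\phi_W(t\kappa)|\leqslant C\,|\det t|^{\epsilon}
\prod_{1\leqslant i<j\leqslant m}|t_i/t_j|^{1/2}.
\end{equation}
Indeed, the asymptotics of $W$ are governed by the exponents of the normalized
Jacquet modules of $\pi$ \cite{LM1}. For the parabolic subgroup of type
$(j,n-j)$, Casselman's criterion for the $\delta_i$ and the geometric lemma
show that the exponents on $G_j$ are at least $-j\vartheta$. This gives
(\ref{gauge}). The same estimate holds for $\widetilde W$. So $\phi_W$ and
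$\phi_W^*$ belong to the Harish-Chandra Schwartz space of
$(N\backslash G_m,\psi)$.

The Whittaker--Plancherel theorem (\cite{De}, see also \cite[\S2.14]{BP})
provides a positive measure $d\sigma$ on the tempered dual of $G_m$, and
orthonormal bases $\mathscr B(\sigma)$ of $\Ww(\sigma,\psi^{-1})$, such that
\begin{equation}\label{plancherel}
\int_{N\backslash G_m}|\phi|^2=
\int\sum_{W'\in\mathscr B(\sigma)}
\Bigl|\int_{N\backslash G_m}\phi\,W'\Bigr|^2d\sigma
\end{equation}
for every $\phi$ in that Schwartz space. By (\ref{gauge}), the
Rankin--Selberg integrals of $W$ and $\widetilde W$ against tempered Whittaker
functions converge absolutely at $s=1/2$. After the change of variable
$g\mapsto w_m{}^tg^{-1}$, their functional equation \cite[2.7]{JPSS} reads
\[
\int_{N\backslash G_m}\phi_W^*\,W'=
\omega_\sigma(-1)^{m}\,\gamma(1/2,\pi\times\sigma,\psi)
\int_{N\backslash G_m}\phi_W\,W'.
\]
Lemma \ref{gamma} and (\ref{plancherel}) therefore give
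\[
\|\phi_W\|_{L^2}\asymp\|\phi_W^*\|_{L^2},
\]
uniformly in $W$. The left side is invariant under $P_n$. It is a norm on
$\pi$: its kernel is a $P_n$-subrepresentation on which the Whittaker
functional vanishes, and this is zero by (D2). The right side is invariant
under the transposed group ${}^tP_n$. So every element of ${}^tP_n$ acts
continuously, and Lemma \ref{one} proves (S$_1$).

\subsection{}\label{speh}

Let $k\geqslant2$ and assume (S$_{k-1}$). We prove (S$_k$). By (D1) and (D3),
both $\pi$ and $\pi^-$ have depth $d$, and $\pi^-$ is bounded by (S$_{k-1}$).
So $E=(\pi^-)^-$ is a bounded irreducible representation of $G_l$, where
$l=n-2d$.

\begin{lemm}\label{Pnorm}
The representation $\pi$ has a $P_n$-bounded norm.
\end{lemm}

\begin{proof}
We check condition (b) of Proposition \ref{criterion}. The representation
$\pi\times\pi^+$ is irreducible and unitary, of depth $2d$, so it satisfies
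(b). Let $0<j<d$. Then $\pi^{[j]}\times(\pi^+)^-$ occurs in
$(\pi\times\pi^+)^{[j+d]}$, and $e((\pi^+)^-)=-(k-1)\sum_id_ix_i=0$. Hence the
exponents of $\pi^{[j]}$ are positive.
\end{proof}

We shall rewrite this norm so that a new symmetry becomes visible. Name the
standard basis of $F^n$, in order,
\[
c_1,\dots,c_l,\ a_1,\dots,a_d,\ b_1,\dots,b_d .
\]
We index matrix entries by these vectors, and write $\mathsf e_{x,y}$ for the
elementary matrices. For $0\leqslant j\leqslant d$, let $M_j$ be the span of
all the $c_i$ and of the $a_i,b_i$ with $i\leqslant j$. We regard $\GL(M_j)$
as the subgroup of $G_n$ which preserves $M_j$ and fixes the other basis
vectors. For $1\leqslant j\leqslant d$, define three subgroups of $\GL(M_j)$:
\begin{itemize}
\item $N_j$ consists of the $1+X$, where $X$ sends $a_j$ and $b_j$ into
$M_{j-1}$ and kills the other basis vectors;
\item $D_j=\GL(M_{j-1})\ltimes N_j$;
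\item $T_j$ consists of the upper unitriangular matrices in $D_j$ which are
the identity on $M_0$.
\end{itemize}
Thus $D_d\subset P_n$ is the group of matrices whose rows $a_d$ and $b_d$ are
those of the identity, and $T_1=N_1$. Put
\[
\theta(u)=\psi\Bigl(\sum_{i=1}^{d-1}u_{a_i,a_{i+1}}+u_{b_i,b_{i+1}}\Bigr).
\]
This is a character of each $T_j$ and each $N_j$, and it is fixed by $G_l$.
For $j\geqslant2$, the $\GL(M_{j-1})$-orbit of $\theta|_{N_j}$ is open, with
stabilizer $D_{j-1}$.

\begin{lemm}\label{exchange}
There is a $D_d$-equivariant embedding
\[
\pi\hookrightarrow\Ind_{G_lN_1\cdots N_d}^{D_d}(E\otimes\theta)
\]
which preserves norms up to equivalence.
\end{lemm}

\begin{proof}
Start from (\ref{embedding}), with $S=G_{n-d}U_d$. The row $a_d$ of an element
of $S$ can be any row vector whose first $n-d$ entries are not all zero. So
$SD_d$ is open in $P_n$, with negligible complement. Also
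$S\cap D_d=P_{n-d}(U_d\cap D_d)$. By \S\ref{induction}, $\pi$ embeds in
$\Ind_{S\cap D_d}^{D_d}(\pi^-\otimes\psi_d)$. Now apply (\ref{embedding}) to
$\pi^-$ and use transitivity. We obtain an embedding, preserving norms up to
equivalence,
\[
\pi\hookrightarrow I_d,\qquad\text{where}\quad
I_j=\Ind_{G_lT_j}^{D_j}(E\otimes\theta).
\]
It is now enough to prove that, for $2\leqslant j\leqslant d$,
\begin{equation}\label{step}
I_j\simeq\Ind_{G_lT_{j-1}N_j}^{D_j}(E\otimes\theta).
\end{equation}
Indeed, the right side is $\Ind_{D_{j-1}N_j}^{D_j}(I_{j-1}\otimes\theta)$, and
$T_1=N_1$, so the lemma follows by induction on $j$.

Consider the vector groups
\[
X=\Bigl\{1+\sum_{i<j}x_i\,\mathsf e_{a_{j-1},b_i}\Bigr\},\qquad
Y=\Bigl\{1+\sum_{i<j}y_i\,\mathsf e_{b_i,a_j}\Bigr\},
\]
on which $\theta$ is trivial, and put $\langle x,y\rangle=\sum_ix_iy_i$. With
$N_j^0=N_j\cap T_j$, we have $N_j=N_j^0\times Y$ and $T_j=T_{j-1}N_j^0X$. The
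group $A=G_lT_jN_j$ therefore has the two decompositions
\[
A=(G_lT_j)\,Y=(G_lT_{j-1}N_j)\,X .
\]
The Haar measures of $Y$ and $X$ are $A$-invariant measures on the two coset
spaces, because $A$ acts on them by affine maps with unipotent linear part. So
restriction of functions gives
\[
\Ind_{G_lT_j}^A(E\otimes\theta)=L^2(Y,E),\qquad
\Ind_{G_lT_{j-1}N_j}^A(E\otimes\theta)=L^2(X,E).
\]
For $\varphi$ in the first space, locally constant and with compact support in
$Y$, put
\[
\varphi'(g)=\int_Y\varphi(yg)\,dy
=\int_{N_j^0\backslash N_j}\theta(u)^{-1}\varphi(ug)\,du\qquad(g\in A).
\]
The group $G_lT_{j-1}$ normalizes $N_j^0$ and $N_j$, fixes $\theta|_{N_j}$,
and acts unipotently on $N_j/N_j^0$. Hence $\varphi'$ has the equivariance
required in the second space. For $x\in X$ and $y\in Y$, we have
\[
yx=x\,\bigl(1-\langle x,y\rangle\,\mathsf e_{a_{j-1},a_j}\bigr)\,y,
\]
and consequently
\[
\varphi'(x)=\int_Y\psi(-\langle x,y\rangle)\,\varphi(y)\,dy .
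\]
Thus the $A$-equivariant map $\varphi\mapsto\varphi'$ is the Fourier
transform. It extends to an isomorphism of the two Hilbert spaces. Inducing
from $A$ to $D_j$ gives (\ref{step}).
\end{proof}

Put $N'=N_2\cdots N_d$ and $H=G_lN_1N'=D_1N'$. A vector $v\in\pi$ is smooth,
so its image under Lemma \ref{exchange} is a locally constant function
$\varphi_v$ on $D_d$. Put $\lambda(v)=\varphi_v(1)$, so that
$\varphi_v(g)=\lambda(gv)$. The map $\lambda$ takes values in the smooth
vectors $E$. It factors through $\tau=\pi_{N',\theta}$, which is a
representation of $D_1$.

\begin{lemm}\label{irreducible}
The representation $\tau$ is irreducible under $G_l$.
\end{lemm}

\begin{proof}
The kernel $\tau_0$ of $\lambda$ in $\tau$ is stable under $D_1$. Apply (L)
successively to $D_d,\dots,D_2$. We find that the compact induction of $\tau$
from $H$ to $D_d$ is a subrepresentation of $\pi$, in which $v$ corresponds to
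the function sending $g$ to the image of $gv$ in $\tau$. If this function
takes values in $\tau_0$, then $\varphi_v=0$, and so $v=0$. Hence $\tau_0=0$.
Thus $\lambda$ embeds $\tau$ in a twist of the irreducible representation $E$.
It is non-zero because $\pi$ is.
\end{proof}

Let $s_j$ be the permutation matrix which exchanges $a_j$ and $b_j$, and let
$s=s_1\cdots s_d$. The element $s$ normalizes every $N_j$, fixes the character
$\theta$ of $N'$, and commutes with $G_l$. By Lemma \ref{irreducible} and
Schur's lemma, it acts on $\tau$ by a sign. So, for $g\in D_d$,
\begin{equation}\label{symmetry}
\varphi_{s_dv}(g)=\lambda(gs_dv)=\pm\lambda(sgs_dv)=\pm\varphi_v(\alpha(g)),
\qquad\text{where }\alpha(g)=sgs_d .
\end{equation}
Here $\alpha(g)=(s_1\cdots s_{d-1})(s_dgs_d)$ belongs to $D_d$. The map
$\alpha$ is an involution of $D_d$, and
\[
\alpha(hgg')=(shs)\,\alpha(g)\,(s_dg's_d)\qquad(h\in H,\ g,g'\in D_d).
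\]
Conjugation by $s$ preserves $H$ and its character $\Delta$. So $\alpha$
carries sections of $D_d\to H\backslash D_d$ to sections, and densities to
densities. It preserves the integral of densities, since the invariant
integral is unique up to a positive scalar and $\alpha^2=1$. By
(\ref{symmetry}) and \S\ref{induction}, we obtain
$\|\varphi_{s_dv}\|\asymp\|\varphi_v\|$.

Hence $s_d$ acts continuously for the norm of Lemma \ref{Pnorm}. It does not
belong to $Z_nP_n$, so Lemma \ref{one} proves (S$_k$). Together with
Proposition \ref{necessary}, this completes the proof of Theorem \ref{main}.

\section{Decay of coefficients}

Lafforgue's theorem \cite{La} gives exponential decay of coefficients for
uniformly bounded representations in higher rank. For irreducible
representations of $G_n$, Theorem \ref{main} gives the sharp rate.

\subsection{}

For $\mu\in\mathbb R^n$, let $\Xi_\mu$ be the spherical function of
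$\nu^{\mu_1}\times\dots\times\nu^{\mu_n}$, with $\Xi_\mu(1)=1$. It is positive
and symmetric in $\mu$. It is also convex in $\mu$, being an integral of
exponentials. Consider a standard representation
$\nu^{y_1}\sigma_1\times\dots\times\nu^{y_s}\sigma_s$, with
$\sigma_i\in\Dd^u$. Let $\mu$ be the vector in which each $y_i$ is repeated
$\deg(\sigma_i)$ times. The coefficients of this representation, and so those
of its Langlands quotient, are $O(\Xi_\mu)$. This follows from
Harish-Chandra's bound for tempered coefficients and the integral formula for
induced coefficients \cite{Wa}. We call $\mu$ the \emph{Langlands exponent} of
the quotient.

\begin{theo}
Let $\pi$ be an infinite-dimensional bounded irreducible representation of
$G_n$. There is an infinite-dimensional unramified unitary irreducible
representation $\pi_0$ such that every coefficient of $\pi$ is bounded by a
multiple of the spherical function of $\pi_0$. If $n\geqslant3$, the
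coefficients of $\pi$ belong to $L^\rho(G_n/Z_n)$ for every $\rho>2(n-1)$.
\end{theo}

\begin{proof}
Write $\pi$ as in (\ref{product}), and choose $0<t<1/2$ with
$|x_i|\leqslant t$ for all $i$. As the product is irreducible, its Langlands
data are the union of those of its factors. So, up to order, its Langlands
exponent $\mu$ consists of the numbers
\[
x_i+(k_i+1)/2-j\qquad(1\leqslant j\leqslant k_i),
\]
each repeated $d_i$ times.

Fix $k$, and put $m_k=\sum_{i:k_i=k}d_i$. The vector in $\mathbb R^{m_k}$
formed by the $x_i$ with $k_i=k$, each repeated $d_i$ times, has sum zero and
entries in $[-t,t]$. The vertices of this polytope have
$\lfloor m_k/2\rfloor$ entries equal to $t$, as many equal to $-t$, and one
entry $0$ if $m_k$ is odd. Let $\pi_0$ be the product, over all $k$, of
$\lfloor m_k/2\rfloor$ copies of $\nu^tu(1,k)\times\nu^{-t}u(1,k)$, and of one
copy of $u(1,k)$ if $m_k$ is odd. It is unramified, irreducible and unitary.
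It is infinite-dimensional because $\sum_km_k>1$. If $\mu_0$ is its Langlands
exponent, then $\mu$ is a convex combination of permutations of $\mu_0$. Hence
$\Xi_\mu\leqslant\Xi_{\mu_0}$.

The last assertion follows from the same assertion for infinite-dimensional
unitary irreducible representations, for which it is known and sharp
\cite{Ho,Oh}.
\end{proof}

\subsection{}

Theorem \ref{main} also gives information on representations which are neither
irreducible nor admissible.

\begin{prop}
Let $\Pi$ be a continuous uniformly bounded representation of $G_n$ on a
Hilbert space, and let $f\in C_c^\infty(G_n)$. Every non-zero boundary point
$c$ of the spectrum of $\Pi(f)$ is an eigenvalue of $\pi(f)$, for some $\pi$
attached to a balanced datum.
\end{prop}

\begin{proof}
Choose a principal congruence subgroup $J$ under which $f$ is bi-invariant.
The Hecke algebra $\mathscr H(G_n,J)$ is finite over its centre, which is a
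finitely generated algebra. Its modules correspond, by an equivalence of
categories, to the representations generated by their $J$-fixed vectors
\cite{BD}.

The number $c$ is an approximate eigenvalue of $\Pi(f)$ on the $J$-fixed
vectors. So it is an eigenvalue on the $J$-fixed vectors of an ultrapower of
$\Pi$, on which $G_n$ still acts by uniformly bounded operators. A generator
of the centre preserves this closed eigenspace, and has an approximate
eigenvalue on it. Pass to an ultrapower again, and repeat for each generator.
We obtain a non-zero $J$-fixed vector on which $f$ acts by $c$ and the centre
acts by a character. It generates a bounded smooth representation of finite
length. Then $c$ is an eigenvalue of $f$ on one of its irreducible
subquotients, and we conclude by Lemma \ref{stable} and Theorem \ref{main}.
\end{proof}

\end{document}
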